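\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bdl}{\boldsymbol\delta}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Uniform power-saving in Elekes-Szab\'o problems}
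\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible variety $V\subset\C^n$ which is not special in the sense of Bays and Breuillard meets a product of $N$-element sets in $O(N^{\dim V-1/5+\eps})$ points, in every arity and codimension. The same saving holds for higher-dimensional co-ordinates and sets in coarse general position, unless $V$ comes from a subgroup of a commutative algebraic group. We show that this exception cannot be narrowed to the special varieties. We also obtain a classification for arbitrary finite sets, with no general position hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Let $V\subset\C^n$ be an irreducible algebraic set. A grid $X_1\times\dots\times X_n$ whose sides have at most $N$ elements contains $O_V(N^{\dim V})$ points of $V$. Elekes and Szab\'o \cite{ES} determined for $n=3$ when this exponent can be lowered, and Bays and Breuillard \cite{BB} did so for every $n$. The answer involves the following notions.

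\begin{definition}
Irreducible varieties $V\subset\prod_{i=1}^nW_i$ and $V'\subset\prod_{i=1}^nW_i'$ are in \emph{co-ordinatewise correspondence} if, over some countable algebraically closed field of definition, they have generic points $a,a'$ with $a_i$ and $a_i'$ interalgebraic for each $i$.

We call $V$ \emph{abelian} if it is in co-ordinatewise correspondence with a connected algebraic subgroup of a product $\prod_iG_i$ of connected commutative algebraic groups.

Following \cite{BB}, $V$ is \emph{special} if, after reordering the co-ordinates, the subgroup can be taken to be a product of subgroups $A_j\le G_j^{n_j}$, where $A_j$ is the identity component of the kernel of a matrix over $\End(G_j)$ whose entries lie in a division subring of $\End(G_j)\otimes\Q$.
\end{definition}

By \cite[Theorem 1.4]{BB}, the exponent $\dim V$ can be lowered exactly when $V\subset\C^n$ is not special. That proof gives no value for the saving and allows it to depend on $V$. Our first result is that an absolute constant will do.

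\begin{theorem}\label{thm:main1}
Let $V\subset\C^n$ be irreducible and not special, and let $\eps>0$. Then for all $X_i\subset\C$ with $|X_i|\le N$,
\[ \Big|V\cap\prod_iX_i\Big|=O_{V,\eps}\big(N^{\dim V-\frac15+\eps}\big). \]
\end{theorem}

Already for surfaces in $\C^3$, this improves the exponent $\frac{11}6$ of \cite{RSZ3,Wang} to $\frac95+\eps$.

\begin{example}
Four pencils of lines in the plane, with distinct centres, define a surface in $\C^4$. If this surface is special then the cross-ratio of the four lines through a variable point is constant (see the proof of Proposition \ref{prop:nogap}), so the centres are collinear. Hence four pencils of $N$ lines with non-collinear centres have $O(N^{9/5+\eps})$ quadruple points. The bound of Roche-Newton and Warren \cite{RW} is $O(N^{11/6})$.
\end{example}

Now let $W_1,\dots,W_n$ be irreducible complex varieties of dimension $d\ge1$. A finite set $X\subset W_i$ is \emph{$\tau$-cgp} (in coarse general position) if every proper irreducible subvariety of complexity at most $\tau$ contains at most $|X|^{1/\tau}$ of its points. An irreducible closed $V\subset\prod_iW_i$ \emph{admits a power-saving by $\eta$} if, for some $\tau$, it has $O(N^{(\dim V-\eta)/d})$ points in every product of $\tau$-cgp sets of size at most $N$. The main theorem of \cite{BB}, Theorem 1.11 there, says that $V$ admits a power-saving by some $\eta>0$ if and only if it is not special.

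\begin{definition}
Let $\M$ be a matroid on $\{1,\dots,n\}$. An irreducible subvariety of a product of $n$ varieties is a \emph{web} of \emph{type} $\M$ and \emph{width} $e\ge1$ if its projection to each set $S$ of co-ordinates has dimension $e\rk(S)$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $W_1,\dots,W_n$ be irreducible of dimension $d$, and let $V\subset\prod_iW_i$ be irreducible and closed, of dimension $kd$ with $k\in\mathbb N$. Then either $V$ is a product of points and of abelian webs of width $d$, or for each $\eps>0$ there is $\tau$ such that
\[ \Big|V\cap\prod_iX_i\Big|=O_{V,\eps}\big(N^{k-\frac15+\eps}\big) \]
for all $\tau$-cgp sets $X_i\subset W_i$ with $|X_i|\le N$.
\end{theorem}

Bays and Breuillard raise the possibility of a \emph{gap}: a constant $\eta(d,n)>0$ such that every non-special $V$ admits a power-saving by $\eta(d,n)$ \cite[Remark 1.14]{BB}. We settle this for all $d$ and $n$. In particular, ``abelian'' cannot be replaced by ``special'' in Theorem \ref{thm:main}.

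\begin{theorem}\label{thm:gap}
A gap $\eta(d,n)$ exists if and only if $d=1$ or $n\le3$. In these cases every positive number less than $\frac15$ is a gap.
\end{theorem}

Finally we remove the general position hypothesis. The sets may then concentrate on subvarieties, so the trivial bound is no longer governed by $\dim V$, and we use a matroid in its place. Say that a constructible set $V\subset\prod_iW_i$ \emph{has type $\M$} if, whenever $i$ is in the span of $S$, fixing the co-ordinates in $S$ of a point of $V$ leaves finitely many possibilities for its $i$-th co-ordinate. If $\M$ has rank $k$, then $V$ has $O_V(N^k)$ points in any grid of side $N$. For example, a ternary relation in which any two co-ordinates determine the third has the type of the uniform matroid $U_{2,3}$.

\begin{theorem}\label{thm:nogp}
For all $n,d$ there is an effective $\eta=\eta(n,d)>0$ with the following property. Let $W_1,\dots,W_n$ be complex varieties of dimension at most $d$, and let $V\subset\prod_iW_i$ be a constructible set of type $\M$, where $\M$ is connected of rank $k\ge1$. Then exactly one of the following holds.
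\begin{enumerate}[(i)]
\item $|V\cap\prod_iX_i|=O_V(N^{k-\eta})$ for all finite sets $X_i\subset W_i$ with $|X_i|\le N$.
\item $V$ contains a dense open subset of an abelian web of type $\M$.
\end{enumerate}
In case (ii), for each $\eps>0$ there are grids of arbitrarily large side $N$ containing at least $N^{k-\eps}$ points of $V$.
\end{theorem}

\begin{remark}
We do not determine the optimal exponents. The constant $\frac15$ cannot be raised above $\frac12$, because of the surface $z=x+(x-y)^2$ \cite{MRWZ}. Our $\eta(n,d)$ in Theorem \ref{thm:nogp} is very small, but it cannot be an absolute constant: Proposition \ref{prop:ddep} shows that necessarily $\eta(3,d)=O(d^{-1/2})$.
\end{remark}

\subsection{Method of proof}
The starting point is the proximity method of Solymosi and Zahl \cite{SZ}. Suppose a surface in $\R^3$ has $N^2/\Delta$ points in a grid, and pair each point $(x,y,z)$ with the next point $(x',y',z)$ on its level curve. Typically $x'$ is one of the $\Delta$ grid values following $x$, and similarly for $y'$. This gives a bipartite graph with about $N\Delta$ vertices $(x,x')$ and $(y,y')$, and $N^2/\Delta$ edges. In the absence of a group it has few $4$-cycles, and Cauchy-Schwarz gives $\Delta\gtrsim N^{1/5}$.

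We replace the ordering of $\R$ by an iterated polynomial partition, which works for arbitrary finite sets in any dimension. One application of the argument then produces symmetries of $V$ which move only the co-ordinates outside a given hyperplane of its matroid. Symmetries attached to different hyperplanes commute. This lets us assemble the group with no further counting, except in the case of three co-ordinates, where a short extra count suffices. That is why the saving does not depend on $n$. For Theorem \ref{thm:nogp} we apply the same argument to a tree of copies of $V$.

\subsection{Related work}
Uniform savings were previously known for hypersurfaces and their higher-dimensional analogues, and for real and complex surfaces in special situations such as that of \cite{RW}. For hypersurfaces in $\C^n$, uniformity was conjectured by de Zeeuw \cite{dZ} and proved by Chernikov, Peterzil and Starchenko \cite{CPS}, with saving $\frac1{11}$ for $n\ge4$. For $n=3$ and any $d$, \cite[\S3]{BB} gives the exponent $2-\frac1{16d}$ where Theorem \ref{thm:main} gives $\frac95+\eps$. Savings better than $\frac15$ are known for hypersurfaces in $\C^4$ ($\frac13$, \cite{RSZ4}) and for real hypersurfaces ($\frac27$ in $\R^3$ \cite{SZ}, and $\frac13$ in higher arity \cite{CPS}). Sharp bounds for sets of small doubling are obtained in \cite{HMS}.

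Bays, Dobrowolski and Zou \cite{BDZ} weaken general position when $V$ is the graph of a group law. Bays and Zou \cite{BZ} remove it in one of three co-ordinates.

We take the pseudo-finite framework, and the use of canonical bases and group configurations, from Hrushovski \cite{Hr} and from \cite{BB}. Iterating partitions of bounded degree is an idea of \cite{ST,FPSSZ}. Playing a conjugacy class against a centraliser, as we do in Proposition \ref{prop:abelian}, goes back to \cite{LP,He}.

\subsection{Organisation of the paper}
Section \ref{sec:setup} fixes the framework, and Section \ref{sec:prox} proves the partition lemma. Section \ref{sec:sym} is purely geometric and recovers groups from symmetries. Section \ref{sec:rich} produces the symmetries. The upper bounds are deduced in Section \ref{sec:asym}, and Section \ref{sec:sharp} contains the constructions.

\section{The non-standard setup}\label{sec:setup}

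\subsection{Coarse dimension}
We work in the setting of \cite[\S2.1]{BB}. Let $K=\C^{\mathcal U}$ be a non-principal ultrapower over $\mathbb N$, and let $\mathbf N=(N_s)_s$ be an infinite non-standard integer. For internal $X$, let $\bdl(X)$ be the standard part of $\log|X|/\log\mathbf N$.

We equip $K$ with a countable language in which $\bdl$ is continuous. It contains the ring language and constants for a countable algebraically closed base field $C$. For a tuple $x$ and a countable set $E$, the number $\bdl(x/E)$ is the infimum of $\bdl(X)$ over the $E$-definable sets $X$ containing $x$. Points of varieties are regarded as tuples by means of affine charts.

Types refer to the full language. Algebraic closure $\acl$, transcendence degree $\trd$, the locus $\loc$, and the words ``independent'' and ``generic'' refer to the field structure over $C$. We use the following standard facts (\cite[\S2.1]{BB}, \cite[\S2.2]{BZ}).
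\begin{enumerate}[(D1)]
\item $\bdl(x,y/E)=\bdl(x/E)+\bdl(y/x,E)$. The number $\bdl(x/E)$ depends only on the type of $(x,E)$, does not increase with $E$, equals $\bdl(x/\acl E)$, and vanishes if $x\in\acl E$.
\item A non-empty $\emptyset$-definable set $X$ contains some $x$ with $\bdl(x)=\bdl(X)$. Given $x$ and countable $E\subset E'$, some $x'$ with the same type as $x$ over $E$ has $\bdl(x'/E')=\bdl(x/E)$. We call $x'$ a \emph{free copy} of $x$ over $E$, it being understood that $E'$ contains all tuples chosen so far.
\item The realisations of the type of $x$ contain an internal set $S$ with $\bdl(S)=\bdl(x)$.
\end{enumerate}
One may add countably many internal sets to the language and then restore continuity. This can only decrease the numbers $\bdl(x/E)$.

\begin{definition}
Let $0\le\sigma<1$. A tuple $x$ is \emph{$\sigma$-general} if $\bdl(x)\le1$, and $\bdl(x/E)\le\sigma$ whenever $\trd(x/E)<\trd(x)$.

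A tuple $a=(a_1,\dots,a_n)$ is \emph{$(\eta,\sigma)$-rich} if $\loc(a)$ is a web whose type is connected of rank $k\ge1$, each $a_i$ is $\sigma$-general, and $\bdl(a)\ge k-\eta$.
\end{definition}

Being $\sigma$-general passes to interalgebraic tuples and, by saturation, to tuples of the same type. It survives enlarging the language.

\begin{lemma}\label{lem:chain}
If $x_1,\dots,x_m$ are $\sigma$-general and $\bdl(x_1,\dots,x_m/E)>m-1+\sigma$, then $\trd(x_1,\dots,x_m/E)=\sum_i\trd(x_i)$.
\end{lemma}
\begin{proof}
Each term $\bdl(x_i/E,x_1,\dots,x_{i-1})$ is at most $1$, so each exceeds $\sigma$.
\end{proof}

\subsection{Group configurations}
The next statement is the group configuration theorem, see \cite[Theorem 3.1]{BB}. It holds in any algebraically closed extension of $C$.

\begin{fact}\label{fact:gc}
Let six tuples be indexed by the edges of the complete graph on four vertices. Suppose that each has transcendence degree $d$, that together they have transcendence degree $3d$, and that in each triangle every tuple is algebraic over the other two. Let $x_1,x_2,x_3$ be a triangle. Then there are a connected algebraic group $G$ over $C$ and independent generics $g_1,g_2\in G$ such that $x_1,x_2,x_3$ are interalgebraic with $g_1,g_2,g_1g_2$ respectively.
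\end{fact}

The independence hypotheses in the usual formulation hold because three edges not forming a triangle form a spanning tree, and so generate all six tuples.

A holomorphic map between open subsets of smooth varieties is \emph{Nash} if it is given by algebraic functions.

\begin{lemma}\label{lem:nash}
A germ $\oplus$ of a commutative Nash group law is Nash isomorphic to the germ at the identity of a connected commutative algebraic group.
\end{lemma}
\begin{proof}
Take independent generic points $x,y,w$ near the identity, and apply Fact \ref{fact:gc} to $x$, $y$, $x\oplus y$, $w$, $y\oplus w$, $x\oplus y\oplus w$. We obtain $G$ and invertible Nash germs $\alpha,\beta,\gamma$ such that $\alpha(x\oplus s)\beta(y\oplus t)=\gamma(x\oplus y\oplus s\oplus t)$ for small $s,t$. Put
\[ \phi(s)=\alpha(x)^{-1}\alpha(x\oplus s),\qquad \psi(t)=\beta(y\oplus t)\beta(y)^{-1}. \]
Then $\phi(s)\psi(t)$ depends only on $s\oplus t$. Hence $\phi=\psi$, and this map is a local isomorphism. As $G$ is connected, it is commutative.
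\end{proof}

\section{Proximity}\label{sec:prox}

We use two results on real polynomials.

\begin{fact}[{\cite[Theorem 4.1]{GK}}]\label{fact:gk}
For finite $P\subset\R^e$ and $R\ge1$, there is a non-zero real polynomial $f$ of degree $O_e(R^{1/e})$ such that each connected component of $\{f\ne0\}$ contains at most $|P|/R$ points of $P$.
\end{fact}

\begin{fact}[{\cite[Theorem A.2]{ST}}]\label{fact:st}
If $Z\subset\C^m$ is a variety of dimension at most $e$ and $g$ is a real polynomial of degree at most $D\ge1$, then $\{x\in Z\cap\R^m:g(x)\ne0\}$ has $O(D^e)$ connected components. The constant depends only on $m$ and the complexity of $Z$.
\end{fact}

Given a partition of each of $r$ sets, a \emph{box} is a product of one part from each partition.

\begin{lemma}\label{lem:partition}
Let $\Gamma_t\subset(\C^m)^r$ be a constructible family such that each of the $r$ projections $\Gamma_t\to\C^m$ has finite fibres. For every $\eps>0$ there is $c>0$ with the following property.

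Let $S$ be a finite set of pairs $(t,x)$ with $x\in\Gamma_t$, on which each $x_i$ takes at most $N$ values, and let $Q\ge1$. Then there are $S'\subset S$ with $|S'|\ge cQ^{-\eps}|S|$ and, for each $i$, a partition of the values of $x_i$ on $S'$ into parts of size at most $\max(1,N/Q)$, such that each set $\{x:(t,x)\in S'\}$ meets at most $c^{-1}Q^{1+\eps}$ boxes.
\end{lemma}
\begin{proof}
Regard $\C^m$ as $\R^{2m}\subset\C^{2m}$. After a linear change of co-ordinates in $\C^{2m}$, the set $\Gamma_t$ consists of the real points of $\Gamma_t^\C:=\Gamma_t\times\overline{\Gamma_t}\subset(\C^{2m})^r$. The projections of $\Gamma_t^\C$ again have finite fibres.

We shrink $S$ and refine the partitions in steps. At each stage we have numbers $e_1,\dots,e_r$, $\Delta$ and $q$, such that every part $P$ of the $i$-th partition has size at most $\max(1,N/q)$ and lies in an irreducible variety $Z_P\subset\C^{2m}$ of dimension $e_i$ and degree at most $\Delta$. Initially the partitions are trivial, $e_i=2m$ and $\Delta=q=1$.

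Let $R=R(\Delta)$ be large, and let $P$ be a part of the $i$-th partition. If $e_i>0$, choose a real linear map $\lambda$ to $\R^{e_i}$ which is injective on $P$ and whose complexification is dominant on $Z_P$. Apply Fact \ref{fact:gk} to $\lambda(P)$, and put $g_P=f\circ\lambda$. This polynomial does not vanish identically on $Z_P$. Call its zeros in $P$ \emph{wall points}, and divide the other points of $P$ into \emph{cells} according to the component of $\{f\neq 0\}$ containing their image. If $e_i=0$, then $P$ is a single point; we regard it as one cell and put $g_P=1$.

We claim that inside a box $P_1\times\dots\times P_r$, each $\Gamma_t$ meets $O_\Delta(R)$ products of cells. Let $e=\min_ie_i$. The closure $Z$ of $\Gamma_t^\C\cap\prod_iZ_{P_i}$ has dimension at most $e$ and complexity $O_\Delta(1)$. This proves the claim if $e=0$. Otherwise $g=\prod_ig_{P_i}(x_i)$ has degree $O(R^{1/e})$, so by Fact \ref{fact:st} the real points of $Z$ where $g\ne0$ form $O_\Delta(R)$ components. Each component meets at most one product of cells, and the claim follows. Fix $R(\Delta)$ so large that the bound in the claim is at most $R^{1+\eps}$, and $R^\eps\ge2$.

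Suppose that at least half of the current elements of $S$ have no wall point among their co-ordinates. Keep only these elements, take the cells as the new parts, and replace $q$ by $Rq$. The size of $S$ is divided by at most $R^\eps$, and the number of boxes met for each $t$ is multiplied by at most $R^{1+\eps}$.

Otherwise there is $i$ such that $x_i$ is a wall point for a proportion at least $\frac1{2r}$ of the elements. Keep only these elements. Split each part $P$ of the $i$-th partition by assigning each wall point to an irreducible component of $Z_P\cap\{g_P=0\}$ containing it. This lowers $e_i$ by one, raises $\Delta$ to a value bounded in terms of $\Delta$, and multiplies the number of boxes met by $O_\Delta(1)$.

The second kind of step occurs at most $2mr$ times, so $\Delta$ and $R$ stay bounded in terms of $\Gamma$ and $\eps$. Stop as soon as $q\ge Q$. Then $q=O(Q)$, and the lemma follows.
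\end{proof}

A \emph{hyperplane} of a matroid of rank $k$ is a flat of rank $k-1$. If $a$ is generic in a web and $H$ is a hyperplane, then the $a_i$ with $i\notin H$ are all interalgebraic over $a_H=(a_h)_{h\in H}$.

\begin{proposition}\label{prop:prox}
Let $a$ be $(\eta,\sigma)$-rich of rank $k$, with $\bdl(a)=k-\eta$. Let $H$ be a hyperplane, $0<\rho<1$ and $\eps>0$. After enlarging the language, there are realisations $b,b'$ of the original type of $a$ with $b_H=b'_H$ such that
\[ \bdl(b,b')\ge k+1-2\eta-\rho-\eps,\qquad \bdl(b_i,b_i')\le2-\rho\quad(i\notin H). \]
\end{proposition}
\begin{proof}
Write $t=a_H$ and $x=(a_i)_{i\notin H}$. Then $x\in\Gamma_t$ for some family $\Gamma$ over $C$ as in Lemma \ref{lem:partition}. By (D3), take an internal set $S$ of realisations of the type of $a$ with $\bdl(S)=k-\eta$. Its projection to each co-ordinate has $\bdl\le1$, and its projection $T$ to the co-ordinates in $H$ has $\bdl(T)\le k-1$.

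Apply Lemma \ref{lem:partition} in each factor of the ultrapower, with $Q=\mathbf N^\rho$ and with $\eps/3$ in place of $\eps$. Let $D$ be the set of pairs of elements of $S'$ which have the same $t$ and lie in the same box. By Cauchy-Schwarz,
\[ |D|\ge c\,|S'|^2\big/\big(|T|\,Q^{1+\eps/3}\big), \]
so $\bdl(D)\ge2(k-\eta)-(k-1)-\rho-\eps$. For $i\notin H$, the projection of $D$ to the two $i$-th co-ordinates has $\bdl\le1+(1-\rho)$. Add $D$ to the language and choose $(b,b')\in D$ by (D2).
\end{proof}

\section{Symmetries of webs}\label{sec:sym}

In this section $V$ is a complex web of width $d$ and connected type $\M$ of rank $k\ge2$, and $W_i$ is the closure of its $i$-th projection.

\subsection{Matroids}
We need three facts about $\M$.
\begin{enumerate}[(M1)]
\item Any two elements lie in a common circuit, and lie outside a common hyperplane.
\item The complement of a hyperplane contains two non-parallel elements.
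\item Each element lies outside at least two hyperplanes. It lies outside at least three, unless $\M$ becomes $U_{2,3}$ when parallel elements are identified.
\end{enumerate}
The first is connectedness of $\M$ and of its dual \cite{Ox}. If the second failed, the hyperplane and its complement would disconnect $\M$.

For the third, note that $i$ lies in a circuit $F$ with $|F|\ge3$. Extend $F\setminus\{i\}$ to a basis $B$. The spans of $B\setminus\{b\}$, for $b\in F\setminus\{i\}$, are $|F|-1$ hyperplanes missing $i$. If $k=2$, the hyperplanes are the parallel classes and (M3) is clear. So suppose that $k\ge3$ and that all circuits through $i$ have size at most $3$. Take a basis $\{i,b,c\}\cup R$ and circuits $\{i,b,b'\}$ and $\{i,c,c'\}$. Then $R\cup\{b,c\}$, $R\cup\{b',c\}$ and $R\cup\{b,c'\}$ span hyperplanes missing $i$. They are distinct, since a flat containing both $b,b'$ or both $c,c'$ contains $i$.

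\subsection{Infinitesimal symmetries}
Call $p\in V$ \emph{regular} if $V$ is smooth at $p$, each $W_i$ is smooth at $p_i$, and each projection $\pi_S$ has rank $d\rk(S)$ at $p$. The regular points form a dense Zariski open set. Near a regular point, each basis of $\M$ gives a co-ordinate system on $V$, and each co-ordinate in the span of $S$ is a Nash function of those in $S$.

A \emph{symmetry} at $p$ is a germ $\xi$ of a holomorphic vector field on $V$ which projects to a vector field $\xi_i$ on $W_i$ for every $i$. Brackets of symmetries are computed co-ordinatewise. For a hyperplane $H$, let $\fg_H$ be the space of symmetries with $\xi_h=0$ for all $h\in H$. If $i\notin H$, then $\ker d\pi_H$ projects isomorphically onto the tangent space of $W_i$. So $\xi\in\fg_H$ is determined by $\xi_i$.

\begin{lemma}\label{lem:sym}
\begin{enumerate}[(a)]
\item An element of $\fg_H$ which vanishes at $p$ is zero, so $\dim\fg_H\le d$. This dimension does not depend on the regular point $p$.
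\item If $H\ne H'$ then $[\fg_H,\fg_{H'}]=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (M2) there is a basis containing two elements $j,l\notin H$. Let $U$ be a small neighbourhood of $p$ which is a product in the corresponding co-ordinates. There is a holomorphic matrix function $\theta$ on $U$ such that any $\xi\in\fg_H$ at a point $q\in U$ satisfies $\xi_j(x_j)=\theta(x)\xi_l(x_l)$ near $q$.

Freeze all the basis co-ordinates except $x_j$ at their values at $q$. The formula then expresses $\xi_j$ linearly in terms of $\xi_l(q_l)$, which proves the first assertion. It also extends $\xi_j$ to the whole $j$-th factor of $U$. The lift of this extension to $\ker d\pi_H$ extends $\xi$, and by analytic continuation it is a symmetry at every point of $U$. So $\dim\fg_H$ is locally constant on the regular locus, which is connected.

(b) Such a bracket has zero components in $H\cup H'$, and this set spans $\M$.
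\end{proof}

\begin{definition}
A \emph{system} at $p$ is a family of subspaces $\fa_H\le\fg_H$ such that, for each $i$, the space $\fa_i:=\{\xi_i:\xi\in\fa_H\}$ is the same for all hyperplanes $H\not\ni i$. By (M1), all the $\fa_H$ and $\fa_i$ have the same dimension, which we call the dimension of the system.
\end{definition}

\begin{lemma}\label{lem:three}
Suppose that $\dim\fg_H=d$ for all $H$, and that $\M$ does not become $U_{2,3}$ when parallel elements are identified. Then $(\fg_H)_H$ is a system.
\end{lemma}
\begin{proof}
For $H\not\ni i$, the $i$-th components of $\fg_H$ form a $d$-dimensional space $\fg_{H,i}$ which spans the tangent spaces of $W_i$ near $p_i$. A vector field commuting with $\fg_{H,i}$ is determined by its value at $p_i$, so the centraliser of $\fg_{H,i}$ has dimension at most $d$. Given $H,H'\not\ni i$, use (M3) to choose $H''\not\ni i$ different from both. By Lemma \ref{lem:sym}(b), each of $\fg_{H,i}$ and $\fg_{H',i}$ equals the centraliser of $\fg_{H'',i}$.
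\end{proof}

\begin{proposition}\label{prop:system}
If $V$ has a system of dimension $e\ge1$ at $p$, then $V$ contains an abelian web $V^\sharp$ of type $\M$ passing through $p$. If $e=d$, then $V^\sharp=V$.
\end{proposition}
\begin{proof}
\emph{Step 1: a linear germ.} By (M3) and Lemma \ref{lem:sym}, each $\fa_i$ is commutative and its non-zero elements do not vanish at $p_i$. So $\zeta\mapsto\exp(\zeta)p_i$ identifies a small ball in $\fa_i$ with a submanifold $\Lambda_i\subset W_i$.

Fix a basis $B$, and for $b\in B$ let $H_b$ be the span of $B\setminus\{b\}$. Then $\fh=\bigoplus_{b\in B}\fa_{H_b}$ is a space of symmetries of dimension $ke$, which we view inside $\bigoplus_i\fa_i$. Its flows carry $p$ to a submanifold $\Lambda\subset V\cap\prod_i\Lambda_i$, which in exponential co-ordinates is a neighbourhood of $0$ in $\fh$. For every basis $B'$ the projection $\fh\to\bigoplus_{i\in B'}\fa_i$ is injective, hence bijective.

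\emph{Step 2: its Zariski closure.} Let $V^\sharp$ and $Z_i$ be the Zariski closures of $\Lambda$ and $\Lambda_i$. They are irreducible, and $V^\sharp=V$ if $e=d$. Having noted that $p\in V^\sharp$, we may move the base point along $\Lambda$ and assume that each $Z_i$ is smooth at $p_i$.

The zeros of a non-zero Nash function on a connected open set lie in a proper subvariety, namely the one defined by the constant term of its minimal polynomial. Therefore:
\begin{itemize}
\item[$(*)$] a Nash identity which holds on a product of $\Lambda_i$'s holds, near the base point, on the corresponding product of $Z_i$'s.
\end{itemize}

For a basis $B'$, let $V_{B'}$ be the germ $\{x\in V:x_i\in Z_i\text{ for }i\in B'\}$. It is the graph of a Nash map on $\prod_{i\in B'}Z_i$. It contains the germ of $\Lambda$, and by $(*)$ it lies in $V^\sharp$. So it is Zariski dense in $V^\sharp$, and $\dim V^\sharp=\sum_{i\in B'}\dim Z_i$ for every basis $B'$. By (M1) and basis exchange, all the $Z_i$ have the same dimension. It follows that $V^\sharp$ is a web of type $\M$.

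\emph{Step 3: group laws.} Given $i$, take a circuit $F$ containing $i$ and two further elements $j,l$. Extend $F\setminus\{l\}$ to a basis, and freeze the basis co-ordinates other than $x_i,x_j$ at $p$. Then $x_l=f(x_i,x_j)$ with $f$ Nash, and the germs $f_1=f(\cdot,p_j)$ and $f_2=f(p_i,\cdot)$ are invertible. On $\Lambda_i\times\Lambda_j$, the map $f$ is linear in exponential co-ordinates. So the Nash operation
\[ x\oplus y:=f_1^{-1}\big(f(x,f_2^{-1}(f_1(y)))\big) \]
on $W_i$ restricts to addition on $\Lambda_i$. By $(*)$, it restricts to a commutative local group law on $Z_i$, and $V_B$ is closed under co-ordinatewise $\oplus$.

By Lemma \ref{lem:nash}, each $(Z_i,\oplus)$ is Nash isomorphic to the germ of a connected commutative algebraic group $G_i$. The image of $V_B$ in $\prod_iG_i$ is an irreducible Nash germ closed under addition, so its Zariski closure is a connected algebraic subgroup. This subgroup is in co-ordinatewise correspondence with $V^\sharp$.
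\end{proof}

\section{Webs with rich generics}\label{sec:rich}

Fix an embedding of the base field $C$ into $\C$. For a rich tuple $a$, we regard $V=\loc(a)$ as a complex web through this embedding. Let $d$ be its width and $k$ its rank.

\subsection{Producing symmetries}

\begin{proposition}\label{prop:core}
Let $a$ be $(\eta,\sigma)$-rich with $k\ge2$, and let $H$ be a hyperplane.
\begin{enumerate}[(a)]
\item If $5\eta+\sigma<1$, then $\fg_H\ne0$.
\item If $5\eta+2\sigma<1$, then $\dim\fg_H=d$.
\end{enumerate}
More precisely, there are generics $b,b'$ of $V$ with $b_H=b'_H$ and a tuple $u$, with $e:=\trd(b'/b)=\trd(u)\ge1$, such that $u$ is independent from $b$ and from $b'$, and
\begin{equation}\label{eq:u}
\acl(b_i,u)=\acl(b_i,b_i')=\acl(b_i',u)\qquad(i\notin H).
\end{equation}
We have $\dim\fg_H\ge e$, and in case (b) we have $e=d$.
\end{proposition}
\begin{proof}
Decreasing $\eta$, assume that $\bdl(a)=k-\eta$. Choose $\rho$ and $\eps>0$ with
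\[ 4\eta+\sigma+2\eps<\rho<1-\eta-\eps, \]
and in case (b) also with $\rho<1-\eta-\sigma-\eps$. Take $b,b'$ from Proposition \ref{prop:prox}. Write $Y=(b,b')$ and $P_i=(b_i,b_i')$. By (M2), fix non-parallel $j,l\notin H$.

Since $\bdl(b)\le k-\eta$, we have $\bdl(b_j'/b)=\bdl(b'/b)\ge1-\eta-\rho-\eps$. This is positive, and in case (b) it exceeds $\sigma$. So $e:=\trd(b'/b)$ is at least $1$, and equals $d$ in case (b). Note that $\trd(Y)=kd+e$.

Let $\tilde Y=(\tilde b,\tilde b')$ be a free copy of $Y$ over $\acl(P_j)$, and write $\tilde P_l=(\tilde b_l,\tilde b'_l)$. Then
\[ \bdl(Y,\tilde Y)=2\bdl(Y)-\bdl(P_j)\ge2k-4\eta-\rho-2\eps. \]
Hence for every $i\notin H$,
\begin{equation}\label{eq:key}
\bdl(Y,\tilde Y/P_i,\tilde P_l)\ge2k-4\eta-\rho-2\eps-2(2-\rho)>2k-4+\sigma.
\end{equation}

Let $B$ be a basis of $H$, and let $R\subset H$ be such that $R\cup\{j,l\}$ is a basis of $\M$. Then $Y$ is algebraic over $(P_i,b_B)$. Also $\tilde Y$ is algebraic over $(P_j,\tilde b_l,\tilde b_R)$, and likewise over $(P_j,\tilde b'_l,\tilde b_R)$. So over $(P_i,\tilde P_l)$, the pair $(Y,\tilde Y)$ is interalgebraic with the $2k-3$ co-ordinates $(b_B,\tilde b_R)$. By \eqref{eq:key} and Lemma \ref{lem:chain},
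\begin{equation}\label{eq:ind}
\trd(b_B,\tilde b_R/P_i,\tilde P_l)=(2k-3)d.
\end{equation}

We draw two consequences. First, $\trd(Y/P_i,\tilde P_l)=(k-1)d=\trd(Y/P_i)$. Thus $\trd(P_i)=d+e$, and $\tilde P_l$ is independent from $Y$ over $P_i$, for every $i\notin H$.

Second, take $i=j$. We have $\trd(\tilde Y/P_j)=(k-1)d$, and $\trd(\tilde Y/P_j,\tilde P_l)\ge(k-2)d$ by \eqref{eq:ind}. So $\trd(\tilde P_l/P_j)\le d$. On the other hand, each of $\tilde b_l$ and $\tilde b'_l$ generates $\tilde Y$ over $(P_j,\tilde b_R)$, so each has transcendence degree $d$ over $P_j$. Passing back from $\tilde Y$ to $Y$,
\begin{equation}\label{eq:line}
\trd(P_l/P_j)=\trd(b_l/P_j)=\trd(b'_l/P_j)=d.
\end{equation}

Let $u$ be a canonical base of $\tilde P_l$ over $\acl(Y)$, that is, a tuple generating the field of definition of the variety $\loc(\tilde P_l/\acl Y)$. By the first consequence, this variety equals $\loc(\tilde P_l/\acl P_i)$ for every $i\notin H$. So $u\in\acl(P_i)$ for all such $i$. Taking $i=j$, the variety also equals $\loc(P_l/\acl P_j)$. Hence $\trd(P_l/u)=d$, and since $u\in\acl(P_l)$ we get $\trd(u)=e$.

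By \eqref{eq:line}, $\trd(b_l/u)=d$, so $b_l'\in\acl(b_l,u)$ and therefore $b'\in\acl(b,u)$. This gives $\trd(u/b)\ge e$, so $u$ is independent from $b$. In the same way it is independent from $b'$. The three fields in \eqref{eq:u} now all have transcendence degree $d+e$, and the middle one contains the other two. So they are equal.

It remains to differentiate. Replace $u$ by a transcendence basis, so that $u\in K^e$, and extend our embedding of $C$ to an embedding of $\acl(Y)$ in $\C$. By \eqref{eq:u}, we have $b_i'=\phi_i(b_i,u)$ for Nash germs $\phi_i$ which are algebraic over $C$, with $\phi_i(\cdot,u)$ invertible. For $i\in H$ take $\phi_i(x,v)=x$. Since $(b,u)$ is generic in $V\times\C^e$, the map $\phi=(\phi_i)_i$ sends a neighbourhood of it into $V$. The partial derivatives of $v\mapsto\phi(\cdot,v)\circ\phi(\cdot,u)^{-1}$ at $v=u$ are $e$ elements of $\fg_H$ at the regular point $b'$. They are linearly independent because $u\in\acl(b,b')$.
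\end{proof}

\subsection{The whole web is abelian}

\begin{proposition}\label{prop:abelian}
If $a$ is $(\eta,\sigma)$-rich and $5\eta+2\sigma<1$, then $V$ is abelian.
\end{proposition}
\begin{proof}
A web of rank $1$ is in co-ordinatewise correspondence with the diagonal in a power of $\mathbb G_a^d$. For $k\ge2$, Proposition \ref{prop:core}(b), Lemma \ref{lem:three} and Proposition \ref{prop:system} give the result, except in the case excluded in Lemma \ref{lem:three}. So, discarding parallel co-ordinates, assume that $\M=U_{2,3}$.

Apply Proposition \ref{prop:core}(b) with $H=\{3\}$. The tuples $b_1,b_2,b_3,b_1',b_2',u$ satisfy the hypotheses of Fact \ref{fact:gc}, with triangles
\[ \{b_1,b_2,b_3\},\quad\{b_1',b_2',b_3\},\quad\{b_1,b_1',u\},\quad\{b_2,b_2',u\}. \]
The conclusion of that fact concerns only the algebraic type of $b$, so it applies to $a$, and we return to the original language. Thus $a_1,a_2,a_3$ are interalgebraic with $x,y,xy$, where $x,y$ are independent generics of a connected algebraic group $G$ over $C$. These three elements are $\sigma$-general, and $\bdl(x,y)\ge2-\eta$. Suppose that $G$ is not commutative.

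Let $(x',y')$ be a free copy of $(x,y)$ over $xy$, and put $c=(x,y,x',y')$. Then $\bdl(c)\ge3-2\eta$. Let $c_2=(x_2,y,x',y_2')$ be a free copy of $c$ over $(y,x')$. Then $\bdl(c,c_2)\ge4-4\eta$. From $xy=x'y'$ and $x_2y=x'y_2'$ we obtain
\begin{equation}\label{eq:conj}
x_2x^{-1}=x'wx'^{-1},\qquad\text{where }w:=y_2'y'^{-1}.
\end{equation}
Now $\bdl(y_2'/c)=\bdl(c_2/c)\ge1-2\eta>\sigma$, so $w$ is generic in $G$. In particular $w$ is not central, and has infinite order. Its centraliser is therefore a proper subgroup of positive dimension, and its conjugacy class is not Zariski dense.

By \eqref{eq:conj}, once $y',y_2',x$ are given, $x_2$ lies in a translate of this conjugacy class. Once $x_2$ is also given, $x'$ lies in a coset of the centraliser. Finally $y$ is determined by the other elements. Hence $4-4\eta\le\bdl(c,c_2)\le3+2\sigma$, which contradicts $5\eta+2\sigma<1$.
\end{proof}

\subsection{Abelian subwebs}
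When $\sigma$ is close to $1$, Proposition \ref{prop:core} gives only some symmetries for each hyperplane, and those for different hyperplanes need not match. We make them match by treating many copies of $V$ at once.

\begin{proposition}\label{prop:tree}
There is an effective $J=J(n,d)\ge1$ with the following property. If $a=(a_1,\dots,a_n)$ is $(\eta,\sigma)$-rich, of rank $k\ge2$ and width at most $d$, and if $J\eta<1-\sigma$, then $V$ has a non-zero system at every regular point $p$.
\end{proposition}
\begin{proof}
Put $\fg_H^0=\fg_H$. Let $\fg_H^{r+1}$ consist of those $\xi\in\fg_H$ such that, for every $j\notin H$ and every hyperplane $H'\not\ni j$, some $\xi'\in\fg_{H'}^r$ has $\xi_j'=\xi_j$. These spaces decrease with $r$. If none of them changes from step $r$ to step $r+1$, then they form a system and never change again. Since $\sum_H\dim\fg_H\le m:=d2^n$, it suffices to show that $\fg_{H_0}^m\ne0$ for one hyperplane $H_0$.

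Form a rooted tree of depth $m$ whose vertices $v$ are labelled by hyperplanes $H_v$. The root has label $H_0$. A vertex $v$ of depth less than $m$ has one child $w$ for each pair $(j,H')$ with $j\notin H_v\cup H'$, and we set $H_w=H'$ and $j_w=j$. The number $T$ of vertices is bounded in terms of $n$ and $d$. Take $J$ to be five times such a bound.

Choose tuples $a^v$ one at a time, starting with $a$ at the root. For a child $w$ of $v$, let $a^w$ be a free copy of $a^v$ over $\acl(a^v_{j_w})$. Let $a^*$ be the concatenation of all the $a^v$, and put $V^*=\loc(a^*)$.

Each new copy has $\bdl\ge k-1-\eta$ over the earlier ones. By Lemma \ref{lem:chain}, it is independent from them over the shared co-ordinate. So $V^*$ is a web whose type is an iterated parallel connection of copies of $\M$. Indeed, when two webs are glued along a co-ordinate, the rank of $S_1\cup S_2$ is $\rk S_1+\rk S_2-1$ if the shared co-ordinate is in the span of both sets, and is $\rk S_1+\rk S_2$ otherwise. This matroid is connected \cite[\S7.1]{Ox}, of rank $k^*=1+T(k-1)$, and $a^*$ is $(T\eta,\sigma)$-rich.

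The co-ordinates $(v,i)$ with $i\in H_v$ form a hyperplane $H^*$: their rank is at most $k^*-1$, and over them all the other co-ordinates are interalgebraic. By Proposition \ref{prop:core}(a) and Lemma \ref{lem:sym}(a), we have $\fg_{H^*}\ne0$ at every regular point of $V^*$.

The locus of $a^w$ over the algebraic closure of the earlier copies equals $\loc(a^v/\acl(a^v_{j_w}))$, and so contains $a^v$. By induction $V^*$ contains $(a,\dots,a)$, and hence it contains $p^*=(p,\dots,p)$. Near $p^*$, the fibre product
\[ \{(x^v)_v\in V^T:x^w_{j_w}=x^v_{j_w}\text{ whenever $w$ is a child of $v$}\} \]
is a manifold of dimension $\dim V^*$, so it coincides with $V^*$. The rank computation above applies equally to its tangent space, so $p^*$ is regular.

A non-zero element of $\fg_{H^*}$ at $p^*$ is thus a family of elements $\xi^v\in\fg_{H_v}$ which agree on shared co-ordinates. These co-ordinates lie outside the relevant hyperplanes, so every $\xi^v$ is non-zero. By induction from the leaves, $\xi^v\in\fg_{H_v}^{m-r}$ when $v$ has depth $r$. At the root this gives $\fg_{H_0}^m\ne0$.
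\end{proof}

\section{Asymptotic consequences}\label{sec:asym}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $k\ge1$. Suppose that the bound fails for some $\eps\in(0,\frac15)$, and put $\eta=\frac15-\eps$. Then for each $s$ there are $s$-cgp sets $X_{i,s}$ of size at most $N_s$ whose product contains more than $sN_s^{k-\eta}$ points of $V$. In particular $N_s\to\infty$.

Let $C\subset\C$ be a countable algebraically closed field of definition, and add the ultraproducts $X_i$ to the language. Then $\bdl(X_i)\le1$, and each proper subvariety of $W_i$ over $K$ meets $X_i$ in a set with $\bdl\le0$. By (D2) there is $a\in V\cap\prod_iX_i$ with $\bdl(a)\ge k-\eta$.

For any $E$, if $\bdl(a_i/E)>0$ then $\trd(a_i/E)=d$. Expand $\bdl(a)$ and $\trd(a)$ by additivity, in any order of the co-ordinates. Since $\bdl(a)>k-1$, at least $k$ steps contribute positively to $\bdl(a)$, and each of these contributes $d$ to $\trd(a)\le kd$. So $a$ is generic in $V$, and every step contributes $0$ or $d$ to $\trd(a)$. Hence $S\mapsto\trd(a_S)/d$ is the rank function of a matroid.

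The variety $V$ is the product of the loci of the $a_S$, where $S$ runs over the connected components of this matroid, and loops give points. For every $S$ we have $\bdl(a_S)\le\rk S$. So each component $S$ which is not a loop has $\bdl(a_S)\ge\rk S-\eta$, and $a_S$ is $(\eta,0)$-rich. By Proposition \ref{prop:abelian}, its locus is abelian.
\end{proof}

\begin{remark}\label{rem:floor}
For any irreducible $V$, the same count of steps gives $\bdl(a)\le\lfloor\dim V/d\rfloor$. So if $d$ does not divide $\dim V$, then $V$ admits a power-saving by every $\eta<1$.
\end{remark}

\begin{lemma}\label{lem:special}
An abelian web of connected type is special if it has width $1$ or has at most three co-ordinates.
\end{lemma}
\begin{proof}
The case of rank $1$ is clear. Otherwise, replace the web by a subgroup $A\le\prod_iG_i$ which projects onto each factor. For a hyperplane $H$, the identity component $A_H$ of $\ker(\pi_H|_A)$ is isogenous to $G_i$ for every $i\notin H$. By (M1), we may therefore assume that all the $G_i$ are the same group $G$.

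If $\dim G=1$, every connected subgroup of $G^n$ is special \cite[\S7.2]{BB}. If $n\le3$, the type is $U_{2,3}$. A generic of $A$ is then a sum of independent generics of $A_{\{1\}}$ and $A_{\{2\}}$. Their third co-ordinates put $A$ in co-ordinatewise correspondence with the graph of addition in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1} and of the existence part of Theorem \ref{thm:gap}]
Let $d=1$ or $n\le3$. By Lemma \ref{lem:special}, a non-special $V$ is not a product of points and abelian webs of width $d$. By Theorem \ref{thm:main} and Remark \ref{rem:floor}, it admits a power-saving by every $\eta<\frac15$. When $d=1$, all finite sets are $\tau$-cgp, and we obtain Theorem \ref{thm:main1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nogp}: if (i) fails then (ii) holds]
Take $J$ from Proposition \ref{prop:tree}, and put
\[ \eta=(J+2)^{-nd-1},\qquad\eta_r=(J+2)^r\eta,\qquad\sigma_r=1-(J+1)\eta_r\qquad(0\le r\le nd). \]
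Let $C_0\subset\C$ be a countable algebraically closed field of definition, and start with $C=C_0$. As in the proof of Theorem \ref{thm:main}, the failure of (i) gives $a\in V(K)$ with $\bdl(a_i)\le1$ for all $i$ and $\bdl(a)\ge k-\eta_0$.

Suppose that $\bdl(a)\ge k-\eta_r$ and that some $a_i$ is not $\sigma_r$-general. Take $E$ with $\trd(a_i/E)<\trd(a_i)$ and $\bdl(a_i/E)>\sigma_r$. Replace $a$ by a free copy of itself over $a_i$, so that $\bdl(a/a_i,E)=\bdl(a/a_i)$. Then
\[ \bdl(a/E)>\sigma_r+(k-\eta_r-1)=k-\eta_{r+1}. \]
Replace $C$ by $\acl(E)$. This lowers $\sum_i\trd(a_i)$, so it can happen at most $nd$ times. We therefore reach some $r\le nd$ for which $\bdl(a)\ge k-\eta_r$ and all the $a_i$ are $\sigma_r$-general.

Since $V$ has type $\M$, each $a_i$ with $i$ in the span of $S$ is algebraic over $a_S$. So every basis $B$ has $\bdl(a_B)=\bdl(a)>k-1+\sigma_r$. By Lemma \ref{lem:chain} its co-ordinates are independent, and none is algebraic, as each has $\bdl>0$. By connectedness and basis exchange, all the $a_i$ have the same transcendence degree. Thus $a$ is $(\eta_r,\sigma_r)$-rich of type $\M$, and $J\eta_r<1-\sigma_r$.

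Embed $C$ in $\C$ over $C_0$, and let $V'$ be the resulting complex web $\loc(a)$. Since $a\in V(K)$, the set $V$ contains a dense open subset $U$ of $V'$. If $k=1$, then $V'$ is abelian. Otherwise take a regular point $p\in U$. Propositions \ref{prop:tree} and \ref{prop:system} give an abelian web $V^\sharp\subset V'$ of type $\M$ through $p$. Then $V^\sharp\cap U$ is a dense open subset of $V^\sharp$ contained in $V$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

\subsection{Grids on abelian webs}

\begin{proof}[End of the proof of Theorem \ref{thm:nogp}]
It remains to prove the last assertion, which also shows that (i) and (ii) exclude each other. Suppose that (ii) holds with a web of width $e$, and fix a basis $B$. Near a generic point, the correspondence with a subgroup is a co-ordinatewise biholomorphism. Composing with exponential maps, we find holomorphic injections $\phi_i$ from a ball around $0\in\C^e$ to $W_i$, and $e\times e$ matrices $\theta_{ib}$, such that
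\begin{equation}\label{eq:linear}
\Big(\phi_i\Big(\sum_{b\in B}\theta_{ib}v_b\Big)\Big)_i\in V\qquad\text{for all small }v_b\in\C^e.
\end{equation}
Here $\sum_b\theta_{ib}v_b=v_i$ when $i\in B$.

Let $t_1,\dots,t_r$ be the entries of these matrices. Let $F_m$ be the set of values at $(t_1,\dots,t_r)$ of the integer polynomials of degree at most $m$ whose coefficients have absolute values summing to at most $(2ke)^m$. Then $|F_m|\to\infty$ and $\log|F_m|=O(m^{r+1})$. Hence $\liminf_m\log|F_{m+1}|/\log|F_m|=1$.

If all the $v_b$ lie in $F_m^e$, then $\sum_b\theta_{ib}v_b\in F_{m+1}^e$. So for small $\lambda>0$, the sets $X_i=\phi_i(\lambda F_{m+1}^e)$ have size $N=|F_{m+1}|^e$, and their product contains at least $|F_m|^{ek}$ points of $V$. For infinitely many $m$, this is at least $N^{k-\eps}$.
\end{proof}

\subsection{Failure of the gap}
The next proposition completes the proof of Theorem \ref{thm:gap}. For $n>4$, repeat the last co-ordinate; the same proof applies.

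\begin{proposition}\label{prop:nogap}
Let $d,m\ge2$, let $\alpha$ be the diagonal $d\times d$ matrix with entries $2^{1/m},3^{1/m},\dots,3^{1/m}$, and let
\[ V=\{(x,y,x+y,x+\alpha y):x,y\in\C^d\}\subset(\C^d)^4. \]
Then $V$ is not special, and it admits no power-saving by any $\eta>d/m$.
\end{proposition}
\begin{proof}
The variety $V$ is a web of type $U_{2,4}$. At a regular point of such a web, the tangent space has the form $\{(x,y,\theta_1x+\theta_2y,\theta_3x+\theta_4y)\}$ with each $\theta_i$ invertible. The conjugacy class of the \emph{cross-ratio} $\theta_2^{-1}\theta_1\theta_3^{-1}\theta_4$ is unchanged by co-ordinatewise local isomorphisms. For a special subgroup of this type, the $\theta_i$ are constant and lie in a division ring acting on the Lie algebra. The cross-ratio of $V$ is $\alpha$, and $(\alpha^m-2)(\alpha^m-3)=0$ with both factors non-zero. So $V$ is not special.

Fix $\tau$, and let $c=\binom{d+\tau}{d}$ and $s=2c\tau$. Choose $\gamma_1,\dots,\gamma_s\in\C^d$ with algebraically independent co-ordinates. Let $X$ be the set of sums $\sum_jf_j(\alpha)\gamma_j$, where the polynomials $f_j$ have degree less than $m$ and coefficients in $\{0,\dots,2L-1\}$. Each diagonal entry $\alpha_\nu$ of $\alpha$ has degree $m$ over $\Q$. So for each $\nu$, the vector
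\[ w_\nu(x)=(f_j(\alpha_\nu))_j\in\overline\Q^{\,s} \]
determines the polynomials $f_j$, and $N:=|X|=(2L)^{ms}$.

Take $x,y\in X$ with all coefficients less than $L$, and with the polynomials of $y$ of degree less than $m-1$. Then $x+y$ and $x+\alpha y$ lie in $X$. So $|V\cap X^4|\ge L^{(2m-1)s}$, which is a constant multiple of $N^{2-1/m}$.

It remains to see that $X$ is $\tau$-cgp for large $L$. A proper subvariety of complexity at most $\tau$ lies in a hypersurface $Z$ defined over a field of transcendence degree at most $c$. Choose a maximal sequence $x^1,\dots,x^h\in X\cap Z$ such that $w_\nu(x^1),\dots,w_\nu(x^h)$ are linearly independent for each $\nu$. The $hd$ co-ordinates of these points are algebraically independent. Hence $hd\le h(d-1)+c$, that is, $h\le c$.

By maximality, for every $x\in X\cap Z$ there is $\nu$ such that $w_\nu(x)$ lies in the span of $w_\nu(x^1),\dots,w_\nu(x^h)$. A vector in this span is determined by $h$ suitable entries. So $|X\cap Z|\le d(2L)^{mc}=dN^{1/(2\tau)}\le N^{1/\tau}$.
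\end{proof}

\subsection{Dependence on the dimension}

\begin{proposition}\label{prop:ddep}
Any constant $\eta(3,d)$ for which Theorem \ref{thm:nogp} holds is $O(d^{-1/2})$.
\end{proposition}
\begin{proof}
Let $r=d-1\ge1$, and choose $m=O(\sqrt r)$ with $\binom{m-1}2-4m>3r$. For an integer polynomial $Q$ of degree at most $m$ on $\C^r\times\C^r$, define $V\subset(\C^r\times\C)^3$ by
\[ b_3=b_1+b_2,\qquad a_3=a_1+a_2+(a_1-a_2)^2+Q(b_1,b_2). \]
This has type $U_{2,3}$. Taking $X_1=X_2=\{1,\dots,L\}^{r+1}$ gives $L^{2r+2}$ points of $V$ in a grid of side $N=O(L^{r+m})$. The resulting exponent is $2-O(d^{-1/2})$. So it suffices to choose $Q$ for which (ii) fails.

If (ii) holds, then \eqref{eq:linear} gives non-constant holomorphic curves $\gamma_i=(\beta_i,\alpha_i)$ with $(\gamma_1(s),\gamma_2(t),\gamma_3(s+t))\in V$ for small $s,t$. The first equation forces $\beta_1(s)=b+sv$ and $\beta_2(t)=b'+tv$ for some $b,b',v$. Put $q(s,t)=Q(b+sv,b'+tv)$. Applying $\mathcal D=\partial_s\partial_t(\partial_s-\partial_t)$ to the second equation gives
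\begin{equation}\label{eq:rank}
\mathcal Dq=2\big(\alpha_1''(s)\alpha_2'(t)-\alpha_1'(s)\alpha_2''(t)\big).
\end{equation}

Suppose that $v=0$. Then $\alpha_1,\alpha_2$ are non-constant, and $\alpha_1''/\alpha_1'=\alpha_2''/\alpha_2'$ is a constant $\lambda$. Applying just $\partial_s-\partial_t$ to the second equation gives
\[ \alpha_1'-\alpha_2'+2(\alpha_1-\alpha_2)(\alpha_1'+\alpha_2')=0. \]
If $\lambda\ne0$, the term in $e^{2\lambda s}$ cannot cancel. If $\lambda=0$, the constants $\alpha_1',\alpha_2'$ must be both opposite and equal, hence zero. So $v\ne0$.

By \eqref{eq:rank}, the matrix of coefficients of $\mathcal Dq$ has rank at most $2$. For fixed $(b,b',v)$ with $v\ne0$, the linear map $Q\mapsto\mathcal Dq$ is onto the polynomials of degree at most $m-3$. These form a space of dimension $\binom{m-1}2$, in which those of rank at most $2$ form a subvariety of dimension at most $4m$. So the rank condition has codimension more than $3r$ in the space of all $Q$. As $(b,b',v)$ has only $3r$ parameters, the polynomials $Q$ which satisfy it for some $(b,b',v)$ are not Zariski dense. Choose an integer polynomial outside this set.
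\end{proof}

\end{document}
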